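\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{conj}[teo]{Conjecture}
\newtheorem{defini}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ws}{\mathrm{ws}}

\title[Zilber--Pink in Hilbert modular varieties]{The Zilber--Pink conjecture for complete subvarieties of Hilbert modular varieties}
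\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G18, 14G35, 11G50}
\keywords{Zilber--Pink conjecture, Hilbert modular varieties, Galois orbits, isogeny estimates}

\begin{document}

\begin{abstract}
We prove the Zilber--Pink conjecture for every complete subvariety, of any dimension, of a Hilbert modular variety of odd prime degree. The proof rests on an effective lower bound for the Galois orbits of abelian varieties of odd dimension that are isogenous to a power of an elliptic curve.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the following conjecture, which goes back to Zilber and Pink (see \cite{Pink}, and \cite{HP16}, \cite{DR} for this formulation).

\begin{conj}[Zilber--Pink Conjecture]\label{ZP}
Let $V$ be a subvariety of a Shimura variety $S$. Then $V$ has only finitely many optimal subvarieties.
\end{conj}

For a subvariety $W$ of $S$, we write $\langle W\rangle$ for the smallest special subvariety containing $W$, and we call $\delta(W)=\dim\langle W\rangle-\dim W$ the defect of $W$. A subvariety $W$ of $V$ is optimal if every subvariety of $V$ strictly containing $W$ has strictly larger defect.

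The optimal subvarieties of defect zero are the maximal special subvarieties of $V$. Their finiteness is the Andr\'e--Oort conjecture, proved by Tsimerman \cite{Tsi} for the moduli space $\cA_g$ of principally polarized abelian varieties of dimension $g$, and by Pila, Shankar, and Tsimerman \cite{PST} in general. Daw, Javanpeykar, and K\"uhne \cite{DJK} gave an effective bound for the degrees of the non-facteur ones. They had in view the Coleman--Oort conjecture, a proof of which has now been announced by Chen \cite{Chen}.

Much less is known in positive defect. Habegger and Pila \cite{HP16} and Daw and Ren \cite{DR} showed that the central difficulty is to bound from below the Galois orbits of optimal points. Such bounds have been obtained for various \emph{curves}: asymmetric curves in $Y(1)^n$ \cite{HP12}, curves with a suitable degeneration (see \cite{DO22}, \cite{DO25}, for example), and, in recent preprints, all curves over $\Qb$ in $\cA_2$ \cite{OAI} and in $Y(1)^3$ \cite{Papas}. The height bounds in these works rely on $V$ having dimension one. In higher dimension, there are results on intersections of positive dimension \cite{DR}, \cite{BKU}, on Hecke orbits \cite{RY}, and on subvarieties that are not defined over $\Qb$ \cite{Gen}.

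Our main result applies in every dimension and over every field of definition. Let $F$ be a totally real field of degree $g$. By a Hilbert modular variety attached to $F$, we mean a quotient $\Gamma\backslash\HH^g$, where $\HH$ is the upper half-plane and $\Gamma\subset\SL_2(F)$ is a congruence subgroup.

\begin{teo}\label{main}
Let $F$ be a totally real field of odd degree $g\geq3$, and let $\ell$ be the least degree of a subfield of $F$ other than $\QQ$. Let $S$ be a Hilbert modular variety attached to $F$. Then Conjecture \ref{ZP} holds for every complete subvariety $V\subset S$ of codimension at most $\ell$.

In particular, if $g$ is prime or, more generally, if the only subfields of $F$ are $\QQ$ and $F$, then it holds for every complete subvariety of $S$.
\end{teo}

The Baily--Borel compactification of $S$ is obtained by adding finitely many points, and $V$ is complete precisely when its closure avoids them. Thus the hypothesis is satisfied by a general complete intersection of any dimension less than $g$.

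\begin{cor}\label{generic}
Suppose that $g\geq 3$ is odd and that the only subfields of $F$ are $\QQ$ and $F$. Let $V\subset S$ be a complete subvariety of dimension at most $g-2$. Then the union of all proper special subvarieties of $S$ meets $V$ in a finite set. In particular, all but finitely many of the abelian varieties parametrized by $V$ are simple, with endomorphism algebra $F$.
\end{cor}

We call an abelian variety an \emph{elliptic power} if it is isogenous to a power of an elliptic curve without complex multiplication, and we denote by $\cE\subset\cA_g(\CC)$ the set of such points. When $g$ is odd, the non-special points on the special curves of $S$ are elliptic powers. We deduce Theorem \ref{main} from the following statement.

\begin{teo}\label{dense}
Let $g$ be odd and let $V\subset\cA_g$ be a complete subvariety such that $\langle V\rangle$ is defined by a Shimura datum with $\QQ$-simple adjoint group. If $V\cap\cE$ is Zariski dense in $V$, then $\delta(V)\leq1$.
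\end{teo}

Complete subvarieties of $\cA_g$ have codimension at least $g$ \cite{vdG}. Hence, for odd $g\geq3$, elliptic powers are never Zariski dense in a complete Hodge generic subvariety of $\cA_g$. This applies, for example, to complete Hodge generic families of Jacobians.

The arithmetic input is the next theorem. In Section \ref{prelim}, we attach two quantities to an elliptic power $A$ over $\Qb$, in addition to its stable Faltings height $h(A)$. The discriminant $\Delta(A)$ measures the complexity of the special curve through $A$. The boundary height $b(A)$ measures how degenerate $A$ is, on average over all places, and it is bounded on any complete subvariety.

\begin{teo}\label{bound}
Let $g$ be odd. There exists an effectively computable constant $c=c(g)$ such that, if $A$ is a principally polarized elliptic power of dimension $g$, defined over a number field of degree $d$, then
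\begin{align*}
\Delta(A)\leq c\,\bigl(b(A)^3\,d\log 2d\bigr)^{8g}\quad\text{and}\quad h(A)\leq c\,\bigl(b(A)^3\,d\log 2d\bigr)^{4g}.
\end{align*}
\end{teo}

No unlikely intersection is assumed here. For instance, it follows that a complete subvariety of $\cA_g$, with $g$ odd, contains only finitely many points of $\cE$ of any given degree over $\QQ$.

The proof runs as follows. Suppose that $b(A)$ is bounded, and let $E^g\to A$ be an isogeny of degree $D$. The height of an elliptic curve comes entirely from the places at which it degenerates. Since $A$ does not degenerate, the isogeny has to absorb the degeneration of $E$, and this forces $h(A)\ll D^{1/g}$. On the other hand, the period theorem gives $\Delta(A)^{1/2}\ll d\cdot h(A)$, up to logarithms. The two estimates can be played against each other if $D$ is smaller than $\Delta(A)^{g/2}$ by a power. We show that, when $g$ is odd, $E$ can be chosen in its isogeny class so that
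\begin{align*}
D\leq 2^g\Delta(A)^{g/2-1/8}.
\end{align*}
The curve $E$ is a kind of median in the Bruhat--Tits tree at each prime, and the saving arises because the median of an odd number of points is one of them.

The idea of opposing a height bound coming from the cusps to an isogeny estimate is due to Bilu and Parent \cite{BP}. The period theorem is due to Masser and W\"ustholz \cite{MW}, who also introduced its use for isogeny estimates. We need the version of Gaudron and R\'emond \cite{GR}, which is linear in the height. The passage from Galois orbits to finiteness follows the Pila--Zannier strategy, as developed in \cite{HP16} and \cite{DR}.

We do not obtain Conjecture \ref{ZP} for subvarieties passing through a cusp, for fields of even degree, or for optimal points that are Hodge generic in a proper Hilbert modular subvariety of dimension greater than one. For even $g$, the two estimates above balance exactly. The finiteness in Theorem \ref{main} is not claimed to be effective.

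\section{Preliminaries}\label{prelim}

\subsection{Conventions}
Subvarieties are closed, irreducible, and defined over $\CC$, unless stated otherwise. We write $X\ll Y$ if $X\leq cY$ for an effectively computable $c>0$ depending only on $g$. A subscript indicates that $c$ may depend on further data, and then no effectivity is claimed.

\subsection{Abelian varieties}
Let $A$ be a principally polarized complex abelian variety of dimension $g$. The lattice $\Lambda=H_1(A,\ZZ)$ carries a unimodular alternating form $\psi$. The space $\Lambda_\RR$ carries a complex structure $J$ and the Euclidean norm $|\cdot|$ given by the Riemann form. For this norm, $\Lambda$ has covolume $1$ and is isometric to its dual lattice $J\Lambda$. We denote by $\rho(A)$ the length of a shortest non-zero element of $\Lambda$. By Minkowski's theorem, $\rho(A)\ll1$.

We will use the period theorem in the following form.

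\begin{teo}[\cite{GR}, Th\'eor\`eme 1.2]\label{period}
Let $(B,\mathcal L)$ be a polarized abelian variety over a number field $K\subset\CC$ of degree $d$. Let $\omega$ be a non-zero period of $B$, and let $B_\omega$ be the smallest abelian subvariety of $B_\CC$ whose tangent space contains $\omega$. Then
\begin{align*}
(\deg_{\mathcal L}B_\omega)^{1/\dim B_\omega}\leq c\,d\,|\omega|^2\max\{1,h(B),\log(d|\omega|^2)\},
\end{align*}
where $|\cdot|$ is given by the Riemann form of $\mathcal L$, and $c$ is an explicit function of $\dim B$.
\end{teo}

Recall that $\deg_{\mathcal L}B_\omega$ is $(\dim B_\omega)!$ times the covolume of the period lattice of $B_\omega$.

\subsection{Elliptic powers}\label{powers}
Suppose that $A$ is isogenous to $E_0^g$, where $\End(E_0)=\ZZ$. Then
\begin{align*}
\Lambda_\QQ=H\otimes U,\qquad H=H_1(E_0,\QQ),\qquad U=\mathrm{Hom}(E_0,A)\otimes\QQ .
\end{align*}
We have $\End(A)\otimes\QQ=\End(U)$. Its commutant in $\End(\Lambda_\QQ)$ is $\End(H)\cong M_2(\QQ)$, and $J\in\End(H_\RR)$. The form $\psi$ is the tensor product of an alternating form on $H$ and a definite symmetric form on $U$. Hence the adjoint of $\alpha\in\End(H)$ with respect to $\psi$ is $\mathrm{tr}(\alpha)-\alpha$, and $|\cdot|$ is the tensor product of Euclidean norms on $H_\RR$ and $U_\RR$.

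\begin{defini}
We denote by $\cO(A)$ the order $\End(H)\cap\End(\Lambda)$ of $\End(H)$, and by $\Delta(A)$ its index in a maximal order. We denote by $D(A)$ the least degree of an isogeny $E^g\to A$, where $E$ ranges over all elliptic curves.
\end{defini}

The ring $\cO(A)\otimes\ZZ_p$ is the commutant of $\End(A)$ on the $p$-adic Tate module. Therefore, $\Delta(A)$ is unchanged when $A$ is conjugated by an automorphism of $\CC$. If $x\in\cE$ corresponds to $A$, we write $\Delta(x)=\Delta(A)$.

A maximal order of $\End(H)$ has covolume $1$ for the Hilbert--Schmidt norm attached to any Euclidean norm on $H_\RR$. The Hilbert--Schmidt norm $\|\cdot\|$ of $\End(\Lambda_\RR)$ restricts to $\sqrt g$ times such a norm. Hence
\begin{align}\label{covol}
\mathrm{covol}(\cO(A),\|\cdot\|)=g^2\Delta(A).
\end{align}

\subsection{The boundary height}
Let $A$ be a principally polarized elliptic power over $\Qb$. Choose a number field $K$ over which $A$ has a semistable model. At a place $v$ of bad reduction, the reduction is totally toric, and we denote by $\Phi_v$ the group of geometric components of the special fibre of the N\'eron model. We define
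\begin{align*}
b(A)=\frac1{[K:\QQ]}\Bigl(\sum_{\sigma:K\to\CC}\rho(A_\sigma)^{-2}+\sum_{v\text{ bad}}|\Phi_v|^{1/g}\log Nv\Bigr),
\end{align*}
where $Nv$ is the size of the residue field. An extension of ramification index $e$ multiplies $|\Phi_v|$ by $e^g$, so $b(A)$ does not depend on $K$. Note that $b(A)\gg1$.

\section{Shimura varieties}

\subsection{Weakly special subvarieties}
Let $(\mathbf G,X)$ be a connected Shimura datum and let $\pi:X\to S=\Gamma\backslash X$ be an associated connected Shimura variety. We regard $X$ as an open subset of its compact dual $\check X$. The special subvarieties of $S$ are the images $\pi(Y)$, where $(\mathbf G',Y)$ is a connected Shimura subdatum. A decomposition $\mathbf G'^{\ad}=\mathbf G_1\times\mathbf G_2$ over $\QQ$, in which either factor may be trivial, induces a splitting $Y=Y_1\times Y_2$. The subvarieties $\pi(Y_1\times\{y\})$ are called weakly special.

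For a subvariety $W$, we denote by $\langle W\rangle_\ws$ the smallest weakly special subvariety containing it, and we put $\delta_\ws(W)=\dim\langle W\rangle_\ws-\dim W$. Weakly optimal subvarieties are defined like optimal ones, with $\delta_\ws$ in place of $\delta$.

We need two standard consequences of the Ax--Schanuel theorem of Mok, Pila, and Tsimerman. The first is \cite{MPT}, Theorem 1.1, applied within $\langle W\rangle_\ws$.

\begin{teo}\label{AS}
Let $Z\subseteq X$ be an irreducible complex analytic subset, let $Z^{\rm Zar}$ be its Zariski closure in $\check X$, and let $W$ be the Zariski closure of $\pi(Z)$ in $S$. Then $\delta_\ws(W)\leq\dim Z^{\rm Zar}-\dim Z$.
\end{teo}

\begin{teo}[\cite{DR}, Proposition 6.3]\label{families}
Let $V\subseteq S$ be a subvariety. There is a finite set of subdata $(\mathbf G',Y)$ such that, for every weakly optimal $W\subseteq V$, we have $\langle W\rangle_\ws=\pi(Y_1\times\{y\})$ for a splitting $Y=Y_1\times Y_2$ of one of them and some $y\in Y_2$.
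\end{teo}

\subsection{Hilbert modular varieties}\label{hilbert}
Finite coverings of Shimura varieties preserve completeness, defects, and optimality. In proving Theorem \ref{main} and Corollary \ref{generic}, we may therefore choose $\Gamma$. We take the stabilizer in $\SL_2(F)$ of $\cO_F\oplus\mathfrak d_F^{-1}$, where $\mathfrak d_F$ is the different. This lattice is unimodular for the form $\mathrm{Tr}_{F/\QQ}\circ\det$, so we obtain a finite morphism of Shimura varieties $S\to\cA_g$. It also preserves defects.

\begin{lem}\label{classification}
Suppose that $g=[F:\QQ]$ is odd, and let $Z\subseteq S$ be a special subvariety of positive dimension, defined by $(\mathbf G',Y)$. Then $\mathbf G'^{\ad}$ is $\QQ$-simple, $Z$ is not complete, and $\dim Z$ is the degree of a subfield of $F$. If $\dim Z=1$, then every non-special point of $Z$ maps to $\cE$.
\end{lem}

\begin{proof}
Let $\mathfrak h\subseteq\mathfrak{sl}_2(F)$ be the Lie algebra of the derived group of $\mathbf G'$. It is a non-zero semisimple Lie algebra over $\QQ$. The $F$-span of a non-zero ideal of $\mathfrak h$ is perfect, so it equals $\mathfrak{sl}_2(F)$. Such an ideal therefore has trivial centralizer, and it follows that $\mathfrak h$ is simple.

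Let $F'$ be the centroid of $\mathfrak h$. The surjection $\mathfrak h\otimes_\QQ F\to\mathfrak{sl}_2(F)$ is the projection onto a simple factor $\mathfrak h\otimes_{F'}F''$, where $F''$ is a field factor of $F'\otimes_\QQ F$. Comparing centroids gives $F''=F$. Thus $F'\subseteq F$ and $\mathfrak h\otimes_{F'}F=\mathfrak{sl}_2(F)$. Hence $\mathfrak h$ is the trace-zero part of a quaternion algebra over $F'$ that is split by $F$. Since $[F:F']$ is odd, this algebra is already split, and $\mathfrak h$ is conjugate to $\mathfrak{sl}_2(F')$ under $\GL_2(F)$. In particular, $\dim Z=[F':\QQ]$. The group $\mathbf G'^\ad$ is isotropic, so $Z$ is not complete.

Suppose that $F'=\QQ$. We can then write $F^2=\QQ^2\otimes F$, with $\mathfrak h=\mathfrak{sl}_2(\QQ)$ acting on the first factor. The complex structure $J$ at a point of $Y$ lies in $\mathfrak{sl}_2(F\otimes\RR)$ and in the Lie algebra of $\mathbf G'_\RR$, so it normalizes $\mathfrak h_\RR$. As the diagonal $\mathfrak{sl}_2(\RR)$ is its own normalizer in $\mathfrak{sl}_2(\RR)^g$, we have $J\in\mathfrak h_\RR$. The corresponding abelian variety is therefore isogenous to a power of an elliptic curve, and this curve has complex multiplication only if the point is special.
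\end{proof}

In particular, every weakly special subvariety of $S$ of positive dimension is special.

\section{Choosing the elliptic curve}\label{choosing}

The purpose of this section is to prove the following inequality. It is the only step in the proof of Theorem \ref{bound} that uses the parity of $g$.

\begin{prop}\label{lattice}
Let $A$ be a principally polarized elliptic power of odd dimension $g$. Then
\begin{align*}
D(A)\leq2^g\Delta(A)^{g/2-1/8}.
\end{align*}
\end{prop}

We keep the notation of Section \ref{powers} and write $\cO=\cO(A)$ and $\Delta=\Delta(A)$.

\subsection{A convex function on the tree}
Fix a prime $p$. Let $K$ be a finite extension of $\QQ_p$, with ring of integers $R$ and valuation $v$ normalized by $v(p)=1$. For $t\in v(K^\times)$, we write $p^t$ for any element of valuation $t$. If $\Lambda_2=\gamma\Lambda_1$ are $R$-lattices in a $K$-vector space, we put $\mathrm{ind}(\Lambda_1,\Lambda_2)=v(\det\gamma)$. This index is additive and is unchanged by extension of $K$.

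For an $R$-lattice $L\subset H_K$, define
\begin{align*}
M(L)=\{w\in U_K:L\otimes w\subseteq\Lambda_R\},\qquad r(L)=\mathrm{ind}(\Lambda_R,L\otimes M(L)).
\end{align*}
The number $r(L)\geq0$ depends only on the homothety class of $L$, and it is also unchanged by extension of $K$.

Let $e_1,e_2$ be a basis of $H_K$, and put
\begin{align*}
L_t=Re_1+Rp^te_2,\qquad M_i=\{w\in U_K:e_i\otimes w\in\Lambda_R\}.
\end{align*}
Choose a basis $w_1,\ldots,w_g$ of $M_1$ and $x_1\leq\cdots\leq x_g$ in $v(K^\times)$ such that the $p^{x_j}w_j$ form a basis of $M_2$. Then $M(L_t)=M_1\cap p^{-t}M_2$ has basis $p^{\max(0,x_j-t)}w_j$, and so
\begin{align}\label{apartment}
r(L_t)=\mathrm{ind}(\Lambda_R,\,e_1\otimes M_1+e_2\otimes M_2)+\sum_{j=1}^g|t-x_j|.
\end{align}
In particular, $r(L_t)$ is a convex function of $t$.

Let $r_p$ denote the minimum of $r$ over the $\ZZ_p$-lattices in $H_{\QQ_p}$. Nothing is gained by extending scalars.

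\begin{lem}\label{descent}
We have $r_p\leq r(L')$ for every $R$-lattice $L'\subset H_K$.
\end{lem}

\begin{proof}
We may assume that $K/\QQ_p$ is Galois. Let $\varpi$ be a uniformizer and let $\epsilon=v(\varpi)$. Let $L$ be a $\ZZ_p$-lattice with $r(L)=r_p$. By a neighbour, we mean a lattice strictly between $\varpi L_R$ and $L_R$. Neighbours correspond to lines in $L_R/\varpi L_R$.

Suppose that $r(L')<r_p$. For a suitable basis of $L_R$, the lattice $L'$ is homothetic to some $L_t$ with $t>0$. By convexity, the neighbour $L_\epsilon$ satisfies $r(L_\epsilon)<r_p$. Any two distinct neighbours are homothetic to $L_\epsilon$ and $L_{-\epsilon}$ for some basis of $L_R$. Hence, by convexity again, there is exactly one neighbour at which $r<r_p$.

This neighbour is fixed by $\mathrm{Gal}(K/\QQ_p)$, so it corresponds to a line defined over $\mathbb F_p$. It is therefore equal to $L_\epsilon$ for a $\ZZ_p$-basis $e_1,e_2$ of $L$. For this basis, the $x_j$ are integers, so the right-hand side of \eqref{apartment} is affine on $[0,1]$. Thus $r(L_1)<r_p$. This is a contradiction, since $L_1$ is defined over $\ZZ_p$.
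\end{proof}

\subsection{Using the polarization}

\begin{lem}\label{duality}
Let $\mathcal R\subset\End(H_K)$ be an $R$-subalgebra, and let $a\in K^\times$ be such that $a\mathcal R\subseteq\cO_R$. Then the largest $\mathcal R$-stable sublattice $\Lambda^-$ of $\Lambda_R$ satisfies
\begin{align*}
\mathrm{ind}(\Lambda_R,\Lambda^-)\leq g\cdot v(a).
\end{align*}
\end{lem}

\begin{proof}
The algebra $\mathcal R$ is finite over $R$, so it is stable under the adjoint involution $\alpha\mapsto\mathrm{tr}(\alpha)-\alpha$. As $\Lambda_R$ is self-dual for $\psi$, it follows that $\Lambda^-=\{\lambda:\mathcal R\lambda\subseteq\Lambda_R\}$ is dual to $\Lambda^+=\mathcal R\Lambda_R$. Now $a\Lambda^+$ is an $\mathcal R$-stable sublattice of $\Lambda_R$, so it lies in $\Lambda^-$. Therefore,
\begin{align*}
2\,\mathrm{ind}(\Lambda_R,\Lambda^-)=\mathrm{ind}(\Lambda^+,\Lambda^-)\leq\mathrm{ind}(\Lambda^+,a\Lambda^+)=2g\cdot v(a).
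\end{align*}
\end{proof}

\begin{lem}\label{local}
If $g$ is odd, then $r_p\leq(g/2-1/8)\,v(\Delta)+g\cdot v(2)$.
\end{lem}

\begin{proof}
Let $\cO^0$ be the trace-zero part of $\cO\otimes\ZZ_p$, with the non-degenerate quadratic form $u\mapsto u^2\in\ZZ_p$. If $p$ is odd, then $\cO^0$ has an orthogonal basis. If $p=2$, then a Jordan splitting of $\cO^0$ has at most one non-diagonal binary block, and such a block has an orthogonal sublattice of index $2$. Moreover, the index of $\ZZ_p\oplus\cO^0$ in $\cO\otimes\ZZ_p$ divides $2$. In all cases, we obtain pairwise anticommuting $u_1,u_2,u_3\in\cO^0$ such that $1,u_1,u_2,u_3$ span a sublattice of $\cO\otimes\ZZ_p$ of index dividing $4$. Put $s_i=v(u_i^2)/2$, and number them so that $0\leq s_1\leq s_2\leq s_3$.

Choose $K$ containing square roots $a_1$ of $u_1^2$ and $a_2$ of $u_2^2$. Let $e_1$ be an eigenvector of $u_1$ with eigenvalue $a_1$, and let $e_2=a_2^{-1}u_2e_1$. In this basis,
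\begin{align*}
u_1=a_1\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad u_2=a_2\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad u_3=a_3\begin{pmatrix}0&1\\-1&0\end{pmatrix},
\end{align*}
with $v(a_i)=s_i$. The $R$-span of $1,u_1,u_2,u_3$ has index $v(4a_1a_2a_3)$ in $\End(L_0)$. All maximal orders of $\End(H_K)$ have the same volume, so this index is at most $v(4\Delta)$. That is,
\begin{align*}
s:=s_1+s_2+s_3\leq v(\Delta).
\end{align*}
If $s_3>s_1+s_2$, we replace $u_3$ with $u_1u_2$. This preserves the shape of the matrices, the ordering of the $s_i$, and the last inequality. We may thus assume that $s_3\leq s_1+s_2$, and hence that $s\leq4s_2$.

We now bound $r_p$ in two ways. First, we have $2a_3\End(L_0)\subseteq\cO_R$, and the largest $\End(L_0)$-stable sublattice of $\Lambda_R$ is $L_0\otimes M(L_0)$. By Lemmas \ref{descent} and \ref{duality},
\begin{align}\label{first}
r_p\leq r(L_0)\leq gs_3+g\cdot v(2).
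\end{align}

Second, let $\mathcal R$ be the algebra of diagonal matrices with entries in $R$. Then $2a_1\mathcal R\subseteq\cO_R$, and the largest $\mathcal R$-stable sublattice of $\Lambda_R$ is $e_1\otimes M_1+e_2\otimes M_2$. By Lemma \ref{duality}, the first term in \eqref{apartment} is at most $gs_1+g\cdot v(2)$. Since $u_2$ preserves $\Lambda_R$, we have $a_2M_1\subseteq M_2$ and $a_2M_2\subseteq M_1$, so $|x_j|\leq s_2$ for all $j$. Take for $t$ the median $x_{(g+1)/2}$. Then
\begin{align*}
\sum_{j=1}^g|t-x_j|=\sum_{j=1}^{(g-1)/2}(x_{g+1-j}-x_j)\leq(g-1)s_2.
\end{align*}
By Lemma \ref{descent},
\begin{align}\label{second}
r_p\leq r(L_t)\leq gs_1+(g-1)s_2+g\cdot v(2).
\end{align}

Averaging \eqref{first} and \eqref{second} gives $r_p\leq gs/2-s_2/2+g\cdot v(2)$. The lemma follows, because $s_2\geq s/4$ and $s\leq v(\Delta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lattice}]
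Choose a $\ZZ$-lattice $L\subset H$ with $\cO\subseteq\End(L)$. If $p\nmid\Delta$, then $\Lambda\otimes\ZZ_p$ is stable under $\End(L\otimes\ZZ_p)$, so $r(L\otimes\ZZ_p)=0$. Modifying $L$ at the remaining primes, we may assume that $r(L\otimes\ZZ_p)=r_p$ for all $p$.

Let $E$ be the elliptic curve $H_\RR/L$ and let $M=\{w\in U:L\otimes w\subseteq\Lambda\}\cong\ZZ^g$. The inclusion $L\otimes M\subseteq\Lambda$ defines an isogeny $E^g\to A$ of degree $\prod_pp^{r_p}$. We conclude by Lemma \ref{local}.
\end{proof}

\section{Upper bounds for heights and discriminants}

In this section, $A$ is a principally polarized elliptic power of dimension $g$ over a number field of degree $d$. We abbreviate $b=b(A)$, $D=D(A)$, and $\Delta=\Delta(A)$.

\subsection{Bounding the height from above}

\begin{prop}\label{height}
We have $h(A)\ll D^{1/g}\,b$.
\end{prop}

\begin{proof}
Let $\varphi:E^g\to A$ be an isogeny of degree $D$. Let $K$ be a number field over which $E$, $A$, and $\varphi$ are defined and have split semistable reduction. We bound the local contributions to the Weil height of $j=j(E)$.

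The pullback of the polarization under $\varphi$ is given by a positive definite integral $g\times g$ matrix of determinant $D$. By Minkowski's theorem, there is a non-zero homomorphism $f:E\to A$ under which the polarization pulls back to $N$ times the principal polarization, with $N\ll D^{1/g}$. Let $\sigma:K\to\CC$, and let $\tau_\sigma$ be the point of the standard fundamental domain corresponding to $E_\sigma$. Then $E_\sigma$ has a period of squared length $1/\mathrm{Im}\,\tau_\sigma$. Its image under $f$ is a non-zero period of $A_\sigma$ of squared length $N/\mathrm{Im}\,\tau_\sigma$. Therefore,
\begin{align*}
\log\max\{1,|\sigma(j)|\}\ll\mathrm{Im}\,\tau_\sigma\leq N\rho(A_\sigma)^{-2}\ll D^{1/g}\rho(A_\sigma)^{-2}.
\end{align*}

Now let $v$ be a finite place with $n=-\mathrm{ord}_v(j)>0$. Over $K_v$, we have rigid uniformizations $E^g=T'/P'$ and $A=T/P$ by split tori. The valuation embeds the period lattices $P'$ and $P$ in the cocharacter lattices $C'$ and $C$ of these tori, with $[C':P']=n^g$ and $[C:P]=|\Phi_v|$ (see \cite{FC}, Chapter III, Section 8). The isogeny induces compatible injections $P'\to P$ and $C'\to C$, and $[P:P']\cdot[C:C']=D$. Hence
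\begin{align*}
n^g\leq[C:P']=|\Phi_v|\cdot[P:P']\leq|\Phi_v|\cdot D.
\end{align*}

Summing over all places, we find that the Weil height of $j$ is $\ll D^{1/g}b$. The Faltings height of $E$ is at most a constant times one plus this Weil height, and $h(A)\leq g\,h(E)+\frac12\log D$ by \cite{Fal}. The result follows, since $b\gg1$.
\end{proof}

\subsection{Relating the discriminant to the height}

\begin{prop}\label{disc}
We have $\Delta^{1/2}\ll d\,b^2\max\{1,h(A),\log(db)\}$.
\end{prop}

\begin{proof}
By the definition of $b$, we can embed the field of definition in $\CC$ so that $\rho(A)^{-2}\leq b$. Let $\omega_1,\ldots,\omega_{2g}$ be a Minkowski reduced basis of $\Lambda$. As $\Lambda$ is isometric to its dual, the transference theorem gives $|\omega_i|^2\ll\rho(A)^{-2}\leq b$. A reduced basis is nearly orthogonal, so $|\sum_ic_i\omega_i|^2\gg b^{-1}\sum_ic_i^2$ for all real $c_i$. Consequently,
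\begin{align}\label{norms}
\sum_{i=1}^{2g}|\alpha\omega_i|^2\gg b^{-1}\|\alpha\|^2\qquad\text{for all }\alpha\in\End(\Lambda_\RR).
\end{align}

Let $B=A^{2g}$, with the product polarization, and let $\omega=(\omega_1,\ldots,\omega_{2g})$. Thus $|\omega|^2\ll b$. The map $\alpha\mapsto(\alpha\omega_i)_i$ identifies $B(\CC)$ with $\End(\Lambda_\RR)/\End(\Lambda)$. The complex structure becomes left multiplication by $J$, the period $\omega$ becomes the identity, and the squared norm becomes the left-hand side of \eqref{norms}.

Since $J\in\End(H_\RR)$, the subtorus $\End(H_\RR)/\cO(A)$ is an abelian surface whose tangent space contains $\omega$. If $B_\omega$ were an elliptic curve, then the subalgebra $\RR+\RR J$ of $\End(H_\RR)$ would be defined over $\QQ$, and $E_0$ would have complex multiplication. Hence $B_\omega$ is this surface. By \eqref{covol} and \eqref{norms}, its degree is $\gg b^{-2}\Delta$. We conclude by Theorem \ref{period}, using $h(B)=2g\,h(A)$.
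\end{proof}

\begin{proof}[Proof of Theorem \ref{bound}]
By Propositions \ref{lattice} and \ref{height},
\begin{align}\label{hDelta}
h(A)\ll b\,\Delta^{1/2-1/(8g)}.
\end{align}
We also have $\max\{1,\log(db)\}\ll b\log2d$. Hence Proposition \ref{disc} yields
\begin{align*}
\Delta^{1/2}\ll b^3\,d\log(2d)\,\Delta^{1/2-1/(8g)},
\end{align*}
which is the bound for $\Delta$. Substituting it into \eqref{hDelta} gives the bound for $h(A)$.
\end{proof}

\section{Galois orbits on complete subvarieties}

\begin{lem}\label{bounded}
Let $V\subset\cA_g$ be a complete subvariety. Then $b(A)\ll_V1$ for all $A$ corresponding to points of $V\cap\cE\cap\cA_g(\Qb)$.
\end{lem}

\begin{proof}
The Zariski closure of $V\cap\cA_g(\Qb)$ is complete and is defined over $\Qb$. Let $V_0$ be the union of its Galois conjugates. Since $V_0(\CC)$ is compact, $\rho$ is bounded below on it. This deals with the archimedean terms.

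For the finite places, we use a smooth toroidal compactification $\overline{\cA}_g$ of the moduli stack over $\ZZ$, with boundary divisor $\partial$ (see \cite{FC}, Chapter IV, Theorem 5.7). Let $\mathcal V$ be the closure in $\overline{\cA}_g$ of the preimage of $V_0$. As $V_0$ is complete, $\mathcal V\cap\partial$ has empty generic fibre, so its structure sheaf is killed by an integer $m\geq1$.

Let $A$ be as in the statement, defined over a sufficiently large number field $K$, and let $v$ be a place of bad reduction. Then $A$ gives a point of $\mathcal V$ with values in the valuation ring of $K_v$. Its intersection multiplicity $n$ with $\partial$ is at most $\mathrm{ord}_v(m)$. By the description of the boundary charts in \emph{loc.\ cit.}, the monodromy pairing of $A$ at $v$ is $\GL_g(\ZZ)$-equivalent to $\sum_in_iQ_i$. Here, the quadratic forms $Q_i$ are the primitive generators of one of the cones defining $\overline{\cA}_g$, and the $n_i\geq0$ have sum $n$. There are finitely many cones up to $\GL_g(\ZZ)$, and $|\Phi_v|$ is the determinant of the monodromy pairing. Hence $|\Phi_v|^{1/g}\ll_V\mathrm{ord}_v(m)$, and the finite places contribute $\ll_V\log m$ to $b(A)$.
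\end{proof}

\begin{prop}\label{LGO}
Let $g$ be odd, let $V\subset\cA_g$ be a complete subvariety, and let $k\subset\CC$ be a finitely generated field. Then, for all $x\in V\cap\cE$,
\begin{align*}
|\Aut(\CC/k)\cdot x|\gg_{V,k}\Delta(x)^{1/(9g)}.
\end{align*}
\end{prop}

\begin{proof}
We may assume that the orbit is finite, of size $d=[k(x):k]$. Let $A$ correspond to $x$. Choosing a full level $3$ structure, we obtain a model of $A$ over an extension of $\QQ(x)$ of degree $\ll1$. By \cite{Sil}, all endomorphisms of $A$ are defined over this extension.

Suppose first that $x\in\cA_g(\Qb)$. Then $[\QQ(x):\QQ]\leq[k\cap\Qb:\QQ]\cdot d$, and the claim follows from Theorem \ref{bound} and Lemma \ref{bounded}.

Now suppose that $x\notin\cA_g(\Qb)$. The field $k\Qb$ is a finite extension of a purely transcendental extension of $\Qb$. Hence $A$ and its endomorphisms spread out to a non-isotrivial family over a smooth irreducible $\Qb$-variety $T$, which admits a dominant rational map of finite degree $\ll_kd$ to a projective space. The monodromy of this family, and the complex structures of its fibres, commute with $\End(A)$. We therefore obtain a non-constant period map $T(\CC)\to\cO^1\backslash\HH$, where $\cO^1$ is the group of elements of determinant $1$ in $\cO(A)$. This map is algebraic, by Borel's theorem. Restricting it to the preimage of a general line shows that the modular curve $\cO^1\backslash\HH$ has gonality $\ll_kd$.

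We regard $\cO(A)$ as a subring of $M_2(\ZZ)$ of index $\Delta=\Delta(x)$. Then $\cO^1$ is a congruence subgroup of $\SL_2(\ZZ)$, and Abramovich's bound for the gonality \cite{Abr} gives $[\SL_2(\ZZ):\cO^1]\ll_kd$. It remains to estimate this index. Let $\Delta_p$ be the $p$-part of $\Delta$. In $M_2(\ZZ_p)$, the group $\GL_2(\ZZ_p)$ has measure at least $3/8$, while $(\cO(A)\otimes\ZZ_p)^\times$ has measure at most $\Delta_p^{-1}$. The determinants of the latter group include all squares, which have index at most $4$ in $\ZZ_p^\times$. By strong approximation,
\begin{align*}
[\SL_2(\ZZ):\cO^1]\geq\prod_{p\mid\Delta}\tfrac3{32}\Delta_p\gg\Delta^{1/2}.
\end{align*}
This finishes the proof.
\end{proof}

\section{The counting argument}

In this section, we prove Theorem \ref{dense}. We use the following form of the Pila--Wilkie theorem. Definable means definable in the o-minimal structure $\RR_{\rm an}$.

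\begin{teo}[\cite{HP16}, Corollary 7.2]\label{count}
Let $\mathcal X\subset\RR^m\times\RR^n$ be definable and let $\epsilon>0$. There exists $c$ with the following property. Suppose that $T\geq1$ and that there are more than $cT^\epsilon$ points $z\in\RR^n$ such that $(\alpha,z)\in\mathcal X$ for some $\alpha\in\QQ^m$ of multiplicative height at most $T$. Then $\mathcal X$ contains a continuous definable path $t\mapsto(\alpha(t),z(t))$ with $\alpha$ semialgebraic and $z$ non-constant.
\end{teo}

Let $V\subset\cA_g$ be as in Theorem \ref{dense}, and assume that $\delta(V)\geq2$. We must show that $V\cap\cE$ is not Zariski dense in $V$.

Let $(\mathbf G,X)$ be a connected Shimura subdatum defining $\langle V\rangle$, with $\mathbf G^\ad$ being $\QQ$-simple. Thus we have a connected Shimura variety $\pi:X\to S$ and a finite morphism $S\to\cA_g$ with image $\langle V\rangle$. Let $\widetilde V\subset S$ be a subvariety mapping onto $V$. It is complete, it has codimension at least $2$, and it lies in no proper special subvariety of $S$.

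\subsection{Removing the exceptional locus}

\begin{lem}\label{exceptional}
There is a proper Zariski closed subset $\widetilde V'$ of $\widetilde V$ containing every subvariety $W\subseteq\widetilde V$ with $\dim W>0$ and $\delta_\ws(W)\leq1$.
\end{lem}

\begin{proof}
It is enough to consider those $W$ that are maximal with these properties, and such $W$ are weakly optimal. The variety $\langle W\rangle_\ws$ has positive dimension, and it is not $S$ because $\dim\widetilde V+1<\dim S$. As $\mathbf G^\ad$ is $\QQ$-simple, $X$ has no non-trivial splitting. Hence the subdatum attached to $W$ by Theorem \ref{families} defines a proper special subvariety of $S$. Finitely many special subvarieties occur in this way, and none of them contains $\widetilde V$.
\end{proof}

\subsection{A definable set}
The points of $X$ are Hodge structures on a fixed symplectic lattice $\ZZ^{2g}$. The Hodge filtration embeds $X\subset\check X$ in the Grassmannian of $g$-planes in $\CC^{2g}$. Since $\widetilde V$ is complete, there is a compact semialgebraic set $\Omega\subset X$ with $\widetilde V\subseteq\pi(\Omega)$. The restriction of $\pi$ to $\Omega$ is definable.

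Let $\mathcal P\subset M_{2g}(\CC)^4$ be the constructible set of quadruples spanning a unital subalgebra isomorphic to $M_2(\CC)$. For $\alpha\in\mathcal P$, let $Y_\alpha$ be the set of kernels of the non-zero nilpotent elements of this subalgebra. The $Y_\alpha$ form a constructible family of rational curves in the Grassmannian. Define
\begin{align*}
\mathcal X=\{(\alpha,z)\in(\mathcal P\cap M_{2g}(\RR)^4)\times\Omega\;:\;z\in Y_\alpha,\ \pi(z)\in\widetilde V\setminus\widetilde V'\}.
\end{align*}

\begin{lem}\label{nopath}
The definable set $\mathcal X$ contains no continuous path $t\mapsto(\alpha(t),z(t))$ with $\alpha$ semialgebraic and $z$ non-constant. In particular, its fibre over any $\alpha$ is finite.
\end{lem}

\begin{proof}
Suppose that there is such a path. The Zariski closure of the image of $\alpha$ has dimension at most $1$, so the curves $Y_{\alpha(t)}$ all lie in a complex algebraic set $Y$ of dimension at most $2$. The complex analytic set $Y\cap\pi^{-1}(\widetilde V)$ contains the uncountably many points $z(t)$. It therefore has an irreducible component $Z$ of positive dimension containing one of them. Let $W\subseteq\widetilde V$ be the Zariski closure of $\pi(Z)$. Then $\dim W>0$ and, by Theorem \ref{AS}, $\delta_\ws(W)\leq2-1$. Lemma \ref{exceptional} gives $W\subseteq\widetilde V'$, contrary to the definition of $\mathcal X$.

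The last assertion follows because an infinite definable set contains a non-constant path.
\end{proof}

Let $V'\subsetneq V$ be the image of $\widetilde V'$, and let $\Sigma=(V\setminus V')\cap\cE$.

\begin{lem}\label{parameter}
For every $x\in\Sigma$, there is a point $(\alpha,z)\in\mathcal X$ such that $z$ maps to $x$ and the entries of $\alpha$ are integers of absolute value $\ll_V\Delta(x)$.
\end{lem}

\begin{proof}
Choose $z\in\Omega$ such that $\pi(z)$ is a point of $\widetilde V$ above $x$. Then $\pi(z)\notin\widetilde V'$. This choice identifies the period lattice of the corresponding abelian variety $A$ with $\ZZ^{2g}$, and $\cO(A)$ with a subring of $M_{2g}(\ZZ)$. Since $\Omega$ is compact, the norm given by the Riemann form is uniformly comparable to the standard norm. By \eqref{covol}, $\cO(A)$ has covolume $\ll_V\Delta(x)$ for the standard norm on matrices. Its non-zero elements have norm at least $1$. By Minkowski's second theorem, it contains a linearly independent quadruple $\alpha$ of elements of norm $\ll_V\Delta(x)$.

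The Hodge filtration at $z$ is the tensor product of a line in $H_\CC$ with $U_\CC$. This is the kernel of a non-zero nilpotent element of $\End(H_\CC)$, so $z\in Y_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
It suffices to show that $\Sigma$ is finite. Let $k$ be a finitely generated field over which $V$ and $V'$ are defined. The group $\Aut(\CC/k)$ preserves $\Sigma$ and the function $\Delta$.

Let $x\in\Sigma$, and apply Lemma \ref{parameter} to each conjugate of $x$. By Proposition \ref{LGO}, we obtain $\gg_V\Delta(x)^{1/(9g)}$ distinct points $z$, each of which lies in a fibre of $\mathcal X$ over a rational point of height $\ll_V\Delta(x)$. By Lemma \ref{nopath} and Theorem \ref{count}, with $\epsilon=1/(10g)$, the number of such $z$ is $\ll_V\Delta(x)^{1/(10g)}$. Hence $\Delta$ is bounded on $\Sigma$.

It follows that only finitely many $\alpha$ occur in Lemma \ref{parameter}. The fibre of $\mathcal X$ over each of them is finite, by Lemma \ref{nopath}. Therefore, $\Sigma$ is finite.
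\end{proof}

\section{Proof of Main Theorem \ref{main}}

We return to the Hilbert modular variety $S$ of Section \ref{hilbert}, with $g\geq3$ odd.

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\dim V>0$.

By Lemma \ref{classification}, we have $\langle W\rangle=\langle W\rangle_\ws$ for every subvariety $W\subseteq S$ of positive dimension. Hence an optimal subvariety $W\subseteq V$ of positive dimension is weakly optimal. By the same lemma, no subdatum has a non-trivial splitting, so Theorem \ref{families} confines $\langle W\rangle$ to a finite set. By optimality, $W$ is an irreducible component of $V\cap\langle W\rangle$. There are therefore only finitely many such $W$.

Now let $x$ be an optimal point of $V$. Then
\begin{align*}
\dim\langle x\rangle=\delta(x)<\delta(V)\leq\mathrm{codim}_SV\leq\ell.
\end{align*}
By Lemma \ref{classification} and the definition of $\ell$, the defect of $x$ is $0$ or $1$.

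The optimal points of defect $0$ are maximal special subvarieties of $V$. They are finite in number by \cite{Tsi}.

Suppose that there are infinitely many optimal points of defect $1$, and let $W\subseteq V$ be an irreducible component of positive dimension of their Zariski closure. The image of $W$ in $\cA_g$ is complete. By Lemma \ref{classification}, it contains a Zariski dense set of points of $\cE$, and its special closure is defined by a datum with $\QQ$-simple adjoint group. Theorem \ref{dense} gives $\delta(W)\leq1$. But $W$ strictly contains an optimal point of defect $1$, and this is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
By Lemma \ref{classification}, the proper special subvarieties of $S$ are points and non-complete curves. Hence every subvariety $W\subseteq V$ of positive dimension satisfies $\langle W\rangle=S$, and so $\delta(W)\geq2$. A point of $V$ lying on a proper special subvariety has defect at most $1$, and it is therefore optimal. By Theorem \ref{main}, there are only finitely many such points. At every other point of $V$, the Mumford--Tate group is the generic one, whose commutant in $\End_\QQ(F^2)$ is $F$.
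\end{proof}

\begin{thebibliography}{DJK20}

\bibitem[Abr96]{Abr} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Int. Math. Res. Not. (1996), 1005--1011.

\bibitem[BKU24]{BKU} G. Baldi, B. Klingler, and E. Ullmo, \emph{On the distribution of the Hodge locus}, Invent. Math. 235 (2024), 441--487.

\bibitem[BP11]{BP} Yu. Bilu and P. Parent, \emph{Serre's uniformity problem in the split Cartan case}, Ann. of Math. 173 (2011), 569--584.

\bibitem[Che26]{Chen} J. Chen, \emph{On the Coleman--Oort conjecture}, preprint, arXiv:2612.29287.

\bibitem[DJK20]{DJK} C. Daw, A. Javanpeykar, and L. K\"uhne, \emph{Effective estimates for the degrees of maximal special subvarieties}, Selecta Math. 26 (2020).

\bibitem[DO22]{DO22} C. Daw and M. Orr, \emph{Quantitative reduction theory and unlikely intersections}, Int. Math. Res. Not. (2022).

\bibitem[DO25]{DO25} C. Daw and M. Orr, \emph{Zilber--Pink in a product of modular curves assuming multiplicative degeneration}, Duke Math. J. (2025).

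\bibitem[DR18]{DR} C. Daw and J. Ren, \emph{Applications of the hyperbolic Ax--Schanuel conjecture}, Compos. Math. 154 (2018), 1843--1888.

\bibitem[Fal83]{Fal} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983), 349--366.

\bibitem[FC90]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Gen26]{Gen} \emph{Generic Zilber--Pink for Shimura varieties}, preprint, arXiv:2612.22702.

\bibitem[GR14]{GR} \'E. Gaudron and G. R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. 89 (2014), 343--403.

\bibitem[HP12]{HP12} P. Habegger and J. Pila, \emph{Some unlikely intersections beyond Andr\'e--Oort}, Compos. Math. 148 (2012), 1--27.

\bibitem[HP16]{HP16} P. Habegger and J. Pila, \emph{O-minimality and certain atypical intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 813--858.

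\bibitem[MPT19]{MPT} N. Mok, J. Pila, and J. Tsimerman, \emph{Ax--Schanuel for Shimura varieties}, Ann. of Math. 189 (2019), 945--978.

\bibitem[MW93]{MW} D. Masser and G. W\"ustholz, \emph{Periods and minimal abelian subvarieties}, Ann. of Math. 137 (1993), 407--458.

\bibitem[Ope26]{OAI} OpenAI, \emph{The $E\times\mathrm{CM}$ component of Zilber--Pink for curves in $\cA_2$}; \emph{Quaternionic division points on curves in the Siegel threefold}; \emph{Elliptic squares and Zilber--Pink for curves in $\cA_2$}, preprints, 2026, \url{github.com/openai/math}.

\bibitem[Pap26]{Papas} G. Papas, \emph{The Zilber--Pink conjecture for curves in $Y(1)^3$}, preprint, arXiv:2611.39180.

\bibitem[Pin05]{Pink} R. Pink, \emph{A common generalization of the conjectures of Andr\'e--Oort, Manin--Mumford, and Mordell--Lang}, preprint, 2005.

\bibitem[PST21]{PST} J. Pila, A. Shankar, and J. Tsimerman, \emph{Canonical heights on Shimura varieties and the Andr\'e--Oort conjecture}, with an appendix by H. Esnault and M. Groechenig, arXiv:2109.08788.

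\bibitem[RY25]{RY} R. Richard and A. Yafaev, \emph{Generalised Andr\'e--Pink--Zannier conjecture for Shimura varieties of abelian type}, Publ. Math. Inst. Hautes \'Etudes Sci. (2025).

\bibitem[Sil92]{Sil} A. Silverberg, \emph{Fields of definition for homomorphisms of abelian varieties}, J. Pure Appl. Algebra 77 (1992), 253--262.

\bibitem[Tsi18]{Tsi} J. Tsimerman, \emph{The Andr\'e--Oort conjecture for $\cA_g$}, Ann. of Math. 187 (2018), 379--390.

\bibitem[vdG99]{vdG} G. van der Geer, \emph{Cycles on the moduli space of abelian varieties}, in: Moduli of curves and abelian varieties, Vieweg, 1999, 65--89.

\end{thebibliography}

\end{document}
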